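\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\LG}{\operatorname{LG}}
\newcommand{\Mult}{\operatorname{Mult}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\UO}{\mathrm{U}/\mathrm{O}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
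\title{On Finiteness and Stability for Graph Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that in each fixed degree, only finitely many simple Hodge structures and Galois representations occur in the cohomology of the complements of all graph hypersurfaces. Each one already occurs for a minor of bounded size, and so do the singularities in each fixed codimension. For highly connected graphs, we show that the complement has the homotopy groups of $\UO$ in a range given by the connectivity. The proofs combine electrical networks with the theory of graph minors.
\end{abstract}

\section{Introduction}
Attach a variable $A_e$ to every edge of a finite graph $G=(V,E)$. Summing over the maximal forests $F$ of $G$ gives the first graph polynomial
\[
\Psi_G(A)=\sum_F\prod_{e\notin F}A_e .
\]
We write $X_G\subset\A^E$ for the affine hypersurface $\Psi_G=0$ and $U_G$ for its complement. The Feynman integral of a primitive graph is the integral of $\Psi_G^{-2}$ over a simplex. Broadhurst and Kreimer~\cite{BK} found multiple zeta values among these numbers, and Bloch, Esnault, and Kreimer~\cite{BEK} related them to the cohomology of the hypersurface. A basic question is therefore which motives occur in this cohomology.

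Kontsevich conjectured that $|U_G(\mathbb F_q)|$ is always a polynomial in $q$. Belkale and Brosnan~\cite{BB} showed instead that, after a localization, these functions generate the counting functions of all schemes of finite type over $\Z$. In particular, infinitely many simple Galois representations occur in the groups $H^*(U_G)$, even up to Tate twist. Brown and Schnetz~\cite{BS} found a K3 surface in a graph of $\phi^4$ theory.

The singularities obey some uniform laws. Patterson~\cite{Pat} identified the multiplicity of a point of $X_G$ with the corank of a symmetric bilinear form. Denham, Schulze, and Walther~\cite{DSW} proved that the singular locus has codimension three for $2$-connected graphs with at least two loops, and Bath and Walther~\cite{BW} proved that irreducible graph hypersurfaces have rational singularities. Following a suggestion of Bloch, Patterson proposed to reach the topology of $X_G$ from that of the generic symmetric determinant, using Stratified Morse Theory.

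Our aim is to show that the universality found by Belkale and Brosnan cannot take place in any bounded degree, and to carry out the comparison with the generic determinant.

The main result, Theorem~\ref{T:main}, states that \emph{for each $d$, only finitely many simple Hodge structures, and finitely many simple $\ell$-adic Galois representations, are subquotients of the groups $H^d(U_G)$ as $G$ ranges over all graphs}. Each simple subquotient of $H^d(U_G)$ already occurs for a minor of $G$ whose size is bounded in terms of $d$. The finiteness extends to each of Patterson's multiplicity strata. Thus, to any fixed order in $1/q$, Kontsevich's conjecture is true once finitely many Galois representations are added to the Tate ones (Corollary~\ref{C:count}). Theorem~\ref{T:sing} is the local counterpart: outside a set of codimension greater than $c$, every singularity of $X_G$ occurs on the hypersurface of a minor whose size is bounded in terms of $c$.

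For highly connected graphs we can say exactly what occurs. By Theorem~\ref{T:bott}, if $G$ has minimum degree at least three and its cyclic connectivity $\kappa$ exceeds an absolute constant, then the natural map from $U_G$ to the space of all nondegenerate symmetric matrices is $(\kappa-1)$-connected. In that range the homotopy groups of $U_G$ satisfy Bott periodicity, and its cohomology is freely generated by the canonical forms studied by Brown~\cite{Br21}.

Theorem~\ref{T:main} resembles Brown's small graphs principle~\cite{Br17}. That principle concerns motivic periods of bounded weight, which come from boundary strata of bounded dimension. Here the varieties have unbounded dimension, and the mechanism is different. On a subvariety of codimension $c$, all but $c$ of the edge variables are generic. The generic edges form an electrical network with $c$ ports, which matters only through its response at the ports. The possible responses fill out a subvariety of a Lagrangian Grassmannian, and we show that only finitely many subvarieties arise.

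For circular planar networks this finiteness is classical~\cite{CIM}, and the Lagrangian view of networks and their minors goes back to Colin de Verdi\`ere~\cite{CdV94}. In general we use the labelled graph minor theorem of Robertson and Seymour~\cite{RS23}. That theorem has been applied to uniform homological questions before, for example to matching complexes by Ai and Shi~\cite{AS}, who also review the program of Miyata, Proudfoot, and Ramos. Its use makes our bounds on the minors ineffective. We also note that our results concern a fixed degree or a stable range. They do not determine the middle cohomology of large graphs.

Section~\ref{S:lag} contains the linear algebra, and Section~\ref{S:net} applies it to networks. The finiteness theorems are proved in Section~\ref{S:fin} and the stability theorem in Section~\ref{S:stab}. Section~\ref{S:con} lists some remaining questions.

\section{Lagrangian Subspaces}\label{S:lag}
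This section recalls linear symplectic reduction and records a simple covering lemma.

\subsection{Notation and Basic Definitions}
Varieties are defined over $\Q$, and $K$ is any field of characteristic zero. Let $\Pi=K^2$ have coordinates $(i,v)$, called current and voltage, and symplectic form $iv'-vi'$. The variety of Lagrangian subspaces of $\Pi^c$ is $\LG_c$. For $t\in\PP^1$, let $L_t\subset\Pi$ be the line $v=ti$, so that $L_\infty$ is the line $i=0$. For $t\in(\PP^1)^k$, put $L_t=\bigoplus_jL_{t_j}$.

\begin{definition}[Reduction]
Let $\Omega=\Omega_{c,k}$ be the open set of pairs $(t,L)\in(\PP^1)^k\times\LG_{c+k}$ with $L\cap(0\oplus L_t)=0$. The \emph{reduction} $r(t,L)$ of such a pair is the projection of $L\cap(\Pi^c\oplus L_t)$ to $\Pi^c$.
\end{definition}

\subsection{Fundamental Lemmas}
\begin{lemma}[Reduction in Stages]\label{L:stages}
Reduction is a morphism $r\colon\Omega_{c,k}\to\LG_c$. Split the coordinates as $t=(t',t'')$. If $(t'',L)\in\Omega$, then
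\[
L\cap(0\oplus L_t)\cong r(t'',L)\cap(0\oplus L_{t'}).
\]
Moreover, $(t,L)\in\Omega$ if and only if $(t'',L)\in\Omega$ and $(t',r(t'',L))\in\Omega$. In that case $r(t,L)=r(t',r(t'',L))$.
\end{lemma}
\begin{proof}
Taking orthogonals in $L\cap(0\oplus L_t)=0$ shows that $L$ and $\Pi^c\oplus L_t$ span $\Pi^{c+k}$. Their intersection therefore has constant dimension $c$ on $\Omega$. It projects injectively to $\Pi^c$, and the image is isotropic because $L$ and $L_t$ are. This proves the first claim.

If $(t'',L)\in\Omega$, projection identifies $r(t'',L)$ with the set of vectors of $L$ whose last components lie in $L_{t''}$. The other claims follow by imposing the conditions given by $t'$ on both sides, and by noting that $(t,L)\in\Omega$ implies $(t'',L)\in\Omega$.
\end{proof}

\begin{lemma}[Coordinate Covering]\label{L:cover}
Let $I$ be a finite set and $k\le|I|$. For every $k$-element subset $J\subseteq I$, let $O_J\subseteq\A^I$ be the preimage of a dense open subset of $\A^{I-J}$. Then the complement of $\bigcup_JO_J$ has codimension greater than $k$.
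\end{lemma}
\begin{proof}
On an irreducible subvariety of codimension at most $k$, some $|I|-k$ coordinates are algebraically independent. The subvariety then dominates some $\A^{I-J}$, so it meets $O_J$.
\end{proof}

\section{Networks}\label{S:net}
Graphs may have loops and multiple edges. We orient the edges and ignore isolated vertices.

\subsection{Response Varieties}
We use the notation of~\cite{Pat}. A \emph{configuration} is a subspace $W\subseteq K^E$. The coordinate functions on $K^E$ are $X_e$, and $a\in K^E$ defines the bilinear form $B_E(a)=\sum a_eX_e^2$. The radical of its restriction to $W$ is $\rad(W,B_E(a))$.

A graph has two configurations: the cycle space $Z_G=H_1(G,K)$ and the cut space $Z_G^\perp$. The latter consists of the gradients $dx$ of functions $x$ on $V$. By~\cite[Proposition~2.2]{BEK}, $\Psi_G$ is the determinant of $B_E$ on $Z_G$. By the main theorem of~\cite{Pat}, the set $\Mult_kX_G$ of points of multiplicity $k$ is the set where this form has corank $k$.

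Kirchhoff's two laws define the Lagrangian subspace
\[
\cL_G=\{(i,v)\in\Pi^E \mid i\in Z_G,\ v\in Z_G^\perp\}.
\]
A cycle $w$ lies in $\rad(Z_G,B_E(a))$ exactly when $(a_ew_e)_e\in Z_G^\perp$. Hence this radical is isomorphic to $\cL_G\cap L_a$.

\begin{definition}[Networks and Responses]
A \emph{network} $\Gamma$ with $c$ \emph{ports} is a graph $G$ with an ordered list of $c$ distinct edges. The other edges are \emph{internal} and form a set $I$. Define
\[
D_\Gamma=\{a\in\A^I\mid(a,\cL_G)\in\Omega\},\qquad
\rho_\Gamma\colon D_\Gamma\to\LG_c,\quad a\mapsto r(a,\cL_G).
\]
The \emph{response variety} $R_\Gamma$ is the closure of the image of $\rho_\Gamma$.
\end{definition}

A vector of $\cL_G\cap(0\oplus L_a)$ satisfies $0=\sum_Ei_ev_e=\sum_Ia_ei_e^2$. Thus $D_\Gamma$ contains all positive rational points. It is dense in $\A^I$, and $R_\Gamma$ is geometrically irreducible. If there are no ports, then $D_\Gamma=U_G$.

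For an ordered subset $J\subseteq I$, let $\Gamma^J$ be the network in which the edges of $J$ have become additional ports. Lemma~\ref{L:stages} gives
\begin{equation}\label{eq:open}
\begin{gathered}
D_\Gamma=\{(t,b)\in\A^J\times D_{\Gamma^J}\mid(t,\rho_{\Gamma^J}(b))\in\Omega\},\\
\rho_\Gamma(t,b)=r(t,\rho_{\Gamma^J}(b)).
\end{gathered}
\end{equation}
If $G^J$ denotes the graph $G$ with ports $J$, the same lemma gives
\begin{equation}\label{eq:corank}
\rad(Z_G,B_E(t,b))\cong\rho_{G^J}(b)\cap L_t\qquad\text{for }(t,b)\in\A^J\times D_{G^J}.
\end{equation}

\subsection{Minors of Networks}
A \emph{minor} of a network is obtained by deleting and contracting internal edges.

\begin{lemma}[Minors are Specializations]\label{L:minor}
Let $\Gamma_1$ be obtained from $\Gamma$ by deleting or contracting an internal edge $e$. There is a $t\in\{0,\infty\}$ such that
\[
D_{\Gamma_1}=\{b\in D_{\Gamma^e}\mid(t,\rho_{\Gamma^e}(b))\in\Omega\},\qquad
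\rho_{\Gamma_1}(b)=r(t,\rho_{\Gamma^e}(b)).
\]
Moreover, $r$ maps $\Omega\cap(\PP^1\times R_{\Gamma^e})$ into $R_\Gamma$. In particular, $R_{\Gamma_1}\subseteq R_\Gamma$.
\end{lemma}
\begin{proof}
If $e$ is not a loop, forgetting $e$ maps $\cL_G\cap\{v_e=0\}$ isomorphically onto $\cL_{G/e}$. If $e$ is not a bridge, it maps $\cL_G\cap\{i_e=0\}$ isomorphically onto $\cL_{G-e}$. For a loop or a bridge, $\cL_{G/e}=\cL_{G-e}$. So in every case the Lagrangian of $\Gamma_1$ is the reduction of $\cL_G$ at $e$ with $t=0$ or $t=\infty$. The formulas follow by applying Lemma~\ref{L:stages} in both orders.

The points $(s,\rho_{\Gamma^e}(b))$ with $(s,b)\in D_\Gamma$ are dense in $\Omega\cap(\PP^1\times R_{\Gamma^e})$. By~\eqref{eq:open}, $r$ maps them into $R_\Gamma$, which proves the rest.
\end{proof}

We need the labelled graph minor theorem~\cite[1.7]{RS23} in the following form. In any infinite sequence of finite directed graphs with edges labelled from a finite set, some term is a minor of a later term, in a way that preserves the labels and directions of the surviving edges.

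\begin{proposition}[Finitely Many Response Varieties]\label{P:resp}
For each $c$ there is an integer $n(c)$ with the following property. Every network with $c$ ports and more than $n(c)$ internal edges has an internal edge whose deletion or contraction preserves the response variety. In particular, $\LG_c$ contains only finitely many response varieties.
\end{proposition}
\begin{proof}
Otherwise there is a sequence of networks of strictly increasing size with no such edge. We may assume that their response varieties all have the same dimension. Label the ports $1,\dots,c$ and the internal edges $0$. Then some term $\Gamma_0$ is a proper minor of a later term $\Gamma$. Let $\Gamma_1$ be the first step on the way from $\Gamma$ to $\Gamma_0$. By Lemma~\ref{L:minor},
\[
R_{\Gamma_0}\subseteq R_{\Gamma_1}\subseteq R_\Gamma.
\]
The outer terms are irreducible of the same dimension. Hence $R_{\Gamma_1}=R_\Gamma$, a contradiction.
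\end{proof}

\section{Finiteness for Graph Hypersurfaces}\label{S:fin}
We begin with the singularities, where Proposition~\ref{P:resp} applies directly, and then turn to cohomology.

\subsection{Singularities of Bounded Codimension}
\begin{theorem}[Singularities Come from Small Minors]\label{T:sing}
For every $c$ and every graph $G$, there is a closed subset of $\C^E$ of codimension greater than $c$ outside which the following holds. The analytic germ of $X_G$ at any point is the product of a smooth germ and a germ of $X_{G_0}$, for some minor $G_0$ of $G$ with at most $c+n(c)$ edges.
\end{theorem}
\begin{proof}
We may assume $|E|\ge c$. Fix a set $J$ of $c$ edges. By Proposition~\ref{P:resp}, the network $G^J$ has a minor $G_0^J$ with at most $n(c)$ internal edges and the same response variety $R$. By generic smoothness, there are dense open sets $D\subseteq D_{G^J}$ and $D_0\subseteq D_{G_0^J}$ that map smoothly onto the same smooth open subset $R^\circ\subseteq R$.

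By~\eqref{eq:corank}, both $X_G\cap(\A^J\times D)$ and $X_{G_0}\cap(\A^J\times D_0)$ are preimages, under smooth surjections, of
\[
\{(t,L)\in\A^J\times R^\circ\mid L\cap L_t\ne0\}.
\]
This proves the claim on $\A^J\times D$. Now vary $J$ and apply Lemma~\ref{L:cover}.
\end{proof}

So finitely many hypersurfaces account for all singularities in codimension at most $c$. No such finite list exists for general configurations, whose polynomials fall into infinitely many contact equivalence classes already in rank four~\cite{DPSW}.

\subsection{Cohomology of Bounded Degree}
We work in either of two settings. In the first, sheaves are constructible $\Q_\ell$-sheaves, and cohomology is taken over $\overline\Q$ with its Galois action. In the second, sheaves are objects in the heart of the constructible $t$-structure on complexes of mixed Hodge modules~\cite[4.6]{Saito}, and cohomology groups are rational mixed Hodge structures. The proofs use base change, excision, the Leray and Mayer--Vietoris spectral sequences, Gysin maps, and Poincar\'e duality, which are available in both.

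A \emph{constituent} of a cohomology group is a simple subquotient. We call a family of groups \emph{bounded} if together they have only finitely many constituents up to isomorphism. No condition is placed on their dimensions.

\begin{theorem}[Finitely Many Constituents]\label{T:main}
Fix $d\ge0$, and let $G$ range over all graphs.
\begin{enumerate}
\item The family $H^d(U_G)$ is bounded.
\item There is an integer $N(d)$ such that every constituent of $H^d(U_G)$ is a constituent of $H^d(U_{G_0})$ for a minor $G_0$ of $G$ with at most $N(d)$ edges.
\item For each $k$, the family $H_c^{2|E|-d}(\Mult_kX_G)(|E|)$ is bounded.
\end{enumerate}
\end{theorem}

To make an induction possible, we allow ports and coefficients. For a network $\Gamma$ with $c$ ports and $n$ internal edges, and a sheaf $\cF$ on $\LG_c$, put
\[
M_d(\Gamma,\cF)=H_c^{2n-d}(D_\Gamma,\rho_\Gamma^*\cF)(n).
\]
This group vanishes for $d<0$ and depends only on the restriction of $\cF$ to $R_\Gamma$.

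\begin{proposition}[Finiteness with Coefficients]\label{P:coeff}
For fixed $d$, $c$, and $\cF$, the family $M_d(\Gamma,\cF)$ is bounded as $\Gamma$ ranges over all networks with $c$ ports.
\end{proposition}

The proof takes two lemmas. Let $\Omega^{\mathrm a}=\Omega_{c,k}\cap(\A^k\times\LG_{c+k})$, with projection $\pi$ to $\LG_{c+k}$. For a set $J$ of $k$ internal edges, \eqref{eq:open} says that $D_\Gamma$ is the fiber product of $\pi$ and $\rho_{\Gamma^J}$. Let $\varphi\colon D_\Gamma\to\Omega^{\mathrm a}$ be the resulting map.

\begin{lemma}[Integrating Out Edges]\label{L:leray}
Let $\cG$ be a sheaf on $\Omega^{\mathrm a}$, and put $\cG_j=R^{2k-j}\pi_!\cG(k)$. Every constituent of $H_c^{2n-d}(D_\Gamma,\varphi^*\cG)(n)$ is a constituent of $M_{d-j}(\Gamma^J,\cG_j)$ for some $0\le j\le2k$. If $\cG$ vanishes on a dense open subset of every fiber of $\pi$, then $\cG_0=\cG_1=0$.
\end{lemma}
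\begin{proof}
Apply base change and the Leray spectral sequence with compact supports to $D_\Gamma\to D_{\Gamma^J}$. The last claim holds because a sheaf on a variety of dimension at most $k-1$ has no compactly supported cohomology above degree $2k-2$.
\end{proof}

\begin{lemma}[Generically Zero Sheaves]\label{L:zero}
Let $d\ge0$, and assume Proposition~\ref{P:coeff} for all smaller values of $d$. Let $\cF$ vanish on a dense open subset of a response variety $R$. Then for each $d'\le d+1$, the family of groups $M_{d'}(\Gamma,\cF)$ with $R_\Gamma=R$ is bounded.
\end{lemma}
\begin{proof}
We may assume that $\cF$ is supported on a proper closed subset $Y$ of $R$. We may also discard the finitely many networks with $n\le d$.

For a set $J$ of $d+1$ internal edges, let $O_J$ be the set of points of $D_\Gamma$ that agree outside $J$ with some point of $D_\Gamma-\rho_\Gamma^{-1}(Y)$. The latter set is dense and open, and coordinate projections are open maps. By Lemma~\ref{L:cover}, the complement of $O=\bigcup O_J$ has dimension at most $n-d-2$. Therefore $H_c^{2n-d'}(O,\rho_\Gamma^*\cF)(n)$ surjects onto $M_{d'}(\Gamma,\cF)$. By the Mayer--Vietoris spectral sequence with compact supports, it suffices to bound the groups
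\begin{equation}\label{eq:MV}
H_c^{2n-d'+p}(O_{J_0}\cap\dots\cap O_{J_p},\rho_\Gamma^*\cF)(n),\qquad p\ge0.
\end{equation}
They vanish for $p>d'$. So we may assume that $J=J_0\cup\dots\cup J_p$ has size $k\le(d+1)(d+2)$.

Make the edges of $J$ into ports. Let $\Omega_h\subseteq\Omega^{\mathrm a}$ be the open set of pairs $(t,L)$ for which there is a $(t',L)\in\Omega^{\mathrm a}$ such that $t'$ agrees with $t$ outside $J_h$ and $r(t',L)\notin Y$. By~\eqref{eq:open}, $O_{J_h}=\varphi^{-1}(\Omega_h)$. Let $\cG$ be the extension by zero of the restriction of $r^*\cF$ to $\bigcap_h\Omega_h$. Then~\eqref{eq:MV} equals $H_c^{2n-d'+p}(D_\Gamma,\varphi^*\cG)(n)$. The sheaf $\cG$ depends only on $k$ and on the positions of the $J_h$ in $J$, so only finitely many such sheaves occur.

The nonempty fibers of $\pi$ are irreducible, and a fiber that meets $\Omega_0$ is not contained in $r^{-1}(Y)$. Hence $\cG$ vanishes on a dense open subset of every fiber. By Lemma~\ref{L:leray}, the constituents of~\eqref{eq:MV} occur in groups $M_{d'-p-j}(\Gamma^J,\cG_j)$ with $j\ge2$. Since $d'-p-j<d$, these form a bounded family.
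\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:coeff}]
We induct on $d$, so that Lemma~\ref{L:zero} is available for every number of ports. By Proposition~\ref{P:resp}, it suffices to treat the networks with a fixed response variety $R$. We do so for all $c$, $R$, and $\cF$ at once, by a second induction on the generic rank $h$ of $\cF|_R$. The case $h=0$ is Lemma~\ref{L:zero}, so let $h>0$.

Suppose that $R_\Gamma=R$ and that $\Gamma$ has more than $n(c)$ internal edges. Delete or contract an edge $e$ to obtain $\Gamma_1$ with $R_{\Gamma_1}=R$. We claim that, apart from a finite list independent of $\Gamma$, every constituent of $M_d(\Gamma,\cF)$ is a constituent of $M_d(\Gamma_1,\cF)$. The proposition follows by repeating this step until we reach one of the finitely many networks with at most $n(c)$ internal edges.

Let $R'=R_{\Gamma^e}$, and let $t\in\{0,\infty\}$ be given by Lemma~\ref{L:minor}. Only finitely many pairs $(R',t)$ occur, so in proving the claim we may fix one. All sheaves below are then independent of $\Gamma$. Define two sheaves on $\LG_{c+1}$ by
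\[
\cF'=R^2\pi_!r^*\cF(1),\qquad \cF''=r(t,\cdot)^*\cF,
\]
where $\cF''$ is extended by zero from the open set on which $r(t,\cdot)$ is defined. By Lemma~\ref{L:leray} and the induction on $d$, the constituents of $M_d(\Gamma,\cF)$ outside a finite list occur in $M_d(\Gamma^e,\cF')$. By Lemma~\ref{L:minor},
\[
M_d(\Gamma^e,\cF'')=M_d(\Gamma_1,\cF).
\]
It remains to compare $\cF'$ and $\cF''$.

Choose a dense open set $R^\circ\subseteq R$ on which $\cF$ is a local system. By Lemma~\ref{L:minor}, the set
\[
P=\{(s,L)\in\Omega\cap(\PP^1\times R')\mid r(s,L)\in R^\circ\}
\]
is open in $\PP^1\times R'$. Since $R_{\Gamma_1}=R$, it contains $\{t\}\times R''$ for a smooth dense open set $R''\subseteq R'$. Over $R''$, the fibers of $P$ and of $\Omega^{\mathrm a}$ are dense open subsets of $\PP^1$, so either can be used to compute $R^2\pi_!$. On $P$, the sheaf $r^*\cF$ is a local system of rank $h$. The Gysin map of the section $L\mapsto(t,L)$ is thus a morphism
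\begin{equation}\label{eq:gysin}
\cF''|_{R''}\longrightarrow\cF'|_{R''}.
\end{equation}
For a local system on a smooth connected curve, $H^2_c(1)$ is the space of monodromy coinvariants, and the Gysin map from any stalk is the quotient map. Therefore~\eqref{eq:gysin} is surjective.

If $\cF'$ has generic rank less than $h$ on $R'$, then the family $M_d(\Gamma^e,\cF')$ is bounded by the induction on $h$, and the claim follows. Otherwise~\eqref{eq:gysin} is an isomorphism after shrinking $R''$. Extending the common restriction by zero gives exact sequences on $R'$,
\[
0\to\mathcal E\to\cF'\to\mathcal C'\to0,\qquad
0\to\mathcal E\to\cF''\to\mathcal C''\to0,
\]
in which $\mathcal C'$ and $\mathcal C''$ are generically zero. They yield exact sequences
\begin{gather*}
M_d(\Gamma^e,\mathcal E)\to M_d(\Gamma^e,\cF')\to M_d(\Gamma^e,\mathcal C'),\\
M_{d+1}(\Gamma^e,\mathcal C'')\to M_d(\Gamma^e,\mathcal E)\to M_d(\Gamma^e,\cF'').
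\end{gather*}
The terms with $\mathcal C'$ and $\mathcal C''$ form bounded families by Lemma~\ref{L:zero}. This proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
(1) Take $c=0$ and the constant sheaf in Proposition~\ref{P:coeff}. By Poincar\'e duality, $M_d$ is the dual of $H^d(U_G)$.

(2) For each of the finitely many constituents, consider the set of graphs for which it occurs in $H^d$. By the graph minor theorem, this set has finitely many minor-minimal members. Let $N(d)$ bound the sizes of all of them.

(3) Discard the graphs with fewer than $d$ edges. The sets $O_J=\A^J\times D_{G^J}$ with $|J|=d$ cover $\A^E$ outside codimension greater than $d$. As in Lemma~\ref{L:zero}, it suffices to treat the sets $\Mult_kX_G\cap O_{J_0}\cap\dots\cap O_{J_p}$ with $p\le d$, in degree $2|E|-d+p$. Put $J=\bigcup J_h$. By~\eqref{eq:open} and~\eqref{eq:corank}, such a set is the preimage in $\A^J\times D_{G^J}$ of one of finitely many locally closed subsets of $\A^{|J|}\times\LG_{|J|}$. Pushing forward along $\A^{|J|}$, as in Lemma~\ref{L:leray}, reduces the claim to Proposition~\ref{P:coeff}.
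\end{proof}

\begin{corollary}[Point Counts to Fixed Order]\label{C:count}
For each $k$ there are finitely many $\ell$-adic Galois representations $M_1,\dots,M_s$ with the following property. For every graph $G$ there are integers $m_j(G)$ such that
\[
\frac{|U_G(\mathbb F_q)|}{q^{|E|}}=\sum_{j=1}^sm_j(G)\operatorname{tr}(\mathrm{Frob}_q\mid M_j)+O_G(q^{-k})
\]
in all but finitely many characteristics.
\end{corollary}
\begin{proof}
By the trace formula, the left side is the alternating sum of the traces of geometric Frobenius on the groups $H_c^{2|E|-d}(U_G)(|E|)$. The $d$-th group has weights at most $-d$ by Deligne's theorem. Apply Theorem~\ref{T:main} for $d<2k$.
\end{proof}

\begin{remark}
The finiteness in Theorem~\ref{T:main}(1) also holds for the second graph hypersurfaces of connected graphs, with fixed rational scalar momenta $p_0,\dots,p_c$, not all zero, at $c+1$ vertices. Join the first of these vertices to the others by ports, and put $p=(p_1,\dots,p_c)$. By Patterson's description of the second polynomial as a configuration polynomial~\cite{Pat}, the complement of its hypersurface is the preimage under $\rho_\Gamma$ of the set of Lagrangians transverse to $Kp\oplus p^\perp$. Proposition~\ref{P:coeff} applies to the constant sheaf on this set, extended by zero.
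\end{remark}

\section{Stability for Graph Hypersurfaces}\label{S:stab}
In this section $K=\C$. For a configuration $W$ of dimension $m$, let $\cS=\Sym^2W^\vee$, let $\cS^\times\subset\cS$ be the set of nondegenerate forms, and let $U_W\subset\C^E$ be its preimage under $B_E$. Thus $U_W=U_G$ for $W=Z_G$. For $W=Z_G^\perp$ we get the complement of the hypersurface of the dual polynomial $\sum_F\prod_{e\in F}A_e$.

A map is \emph{$k$-connected} if it is bijective on $\pi_j$ for $j<k$ and surjective on $\pi_k$. The space $\cS^\times=\mathrm{GL}_m(\C)/\mathrm O_m(\C)$ is homotopy equivalent to $\mathrm U(m)/\mathrm O(m)$, whose map to the stable space $\UO$ is $m$-connected.

\subsection{Connectivity}
For $F\subseteq E$, write $W^F=W\cap\C^F$.

\begin{definition}[Connectivity of a Configuration]
A \emph{separation} of $W$ is a partition $E=S\sqcup T$ with $W^S\ne0$ and $W^T\ne0$. If a separation exists, let $\kappa(W)$ be the minimum of
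\[
m+1-\dim W^S-\dim W^T
\]
over all separations. Note that $1\le\kappa(W)\le m-1$.
\end{definition}

This is the vertical connectivity of the matroid of $W$. Let $G$ be connected. Then $\kappa(Z_G^\perp)$ is the vertex connectivity of $G$, and $\kappa(Z_G)$ is its \emph{cyclic connectivity}; see~\cite[Section~8.6]{Oxley}. The latter is the least number of vertices shared by $S$ and $T$, over the partitions of $E$ in which both parts contain a cycle. It tends to infinity along any family of bounded-degree expanders of growing girth.

\begin{theorem}[Bott Periodicity for Graph Hypersurfaces]\label{T:bott}
There is an absolute constant $\kappa_0$ with the following property. Let $G$ be a connected graph, and suppose that either
\begin{enumerate}
\item $W=Z_G^\perp$ and $\kappa=\kappa(W)$ is defined, or
\item $W=Z_G$, every vertex has degree at least three, and $\kappa=\kappa(W)\ge\kappa_0$.
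\end{enumerate}
Then the maps from $U_W$ to $\cS^\times$ and to $\UO$ are $(\kappa-1)$-connected.
\end{theorem}

The proof occupies the next two subsections.

\subsection{Comparison with the Generic Determinant}
The rank strata of $\cS$ are the finitely many orbits of $\mathrm{GL}(W)$, so they form a Whitney stratification. The normal space to the stratum of a form with radical $N$ is $\Sym^2N^\vee$. Hence $B_E\colon\C^E\to\cS$ fails to be transverse to the strata exactly on
\[
\Sigma=\{a\mid\text{the }X_e^2\text{ do not span }\Sym^2\rad(W,B_E(a))^\vee\}.
\]
This is a closed cone, being the projection of a closed subset of $\C^E\times\PP(\Sym^2W)$. The transversality condition is a form of Colin de Verdi\`ere's Strong Arnold Property~\cite{CdV90}.

\begin{proposition}[Lefschetz Comparison]\label{P:lef}
If $\codim\Sigma\ge\tau\ge1$, then $U_W\to\cS^\times$ is $(\tau-1)$-connected.
\end{proposition}
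\begin{proof}
Let $\mathcal A\subseteq\cS$ be the image of $B_E$. For a subspace $P\subseteq\cS$, put $P^\times=P\cap\cS^\times$. Then $U_W\to\mathcal A^\times$ is a homotopy equivalence. If $\Sigma$ is empty, transversality at $0$ gives $\mathcal A=\cS$. Otherwise $\Sigma$ is the preimage of a cone of codimension at least $\tau$ in $\mathcal A$.

We use the Zariski--Lefschetz theorem of Stratified Morse Theory~\cite[Part~II, 1.2]{GM}: the inclusion of a general $k$-dimensional linear section into a Zariski open subset of projective space is $k$-connected. Passing to $\C^*$-bundles, $P^\times\to\mathcal A^\times$ is $(\tau-1)$-connected for a general $\tau$-dimensional $P\subseteq\mathcal A$. The same holds for $P_1^\times\to\cS^\times$ with a general $\tau$-dimensional $P_1\subseteq\cS$.

Consider the $\tau$-dimensional subspaces of $\cS$ whose projectivizations are transverse to all rank strata. They form a constructible subset of the Grassmannian that is open by Whitney's conditions, so this subset is Zariski open and connected. By Bertini's theorem it contains $P_1$. It also contains $P$, because $P$ meets the image of $\Sigma$ only at $0$ and is transverse, inside $\mathcal A$, to the induced strata elsewhere. By Thom's first isotopy lemma, the sets of nondegenerate forms in these subspaces form a locally trivial family. Moving along a path from $P_1$ to $P$ shows that $P^\times\to\cS^\times$ is $(\tau-1)$-connected.

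In $P^\times\to\mathcal A^\times\to\cS^\times$, the first map and the composite are now $(\tau-1)$-connected. Hence so is the second map.
\end{proof}

\subsection{The Nontransverse Locus}
Let $\Sigma'$ be the set of $a$ for which $\rad(W,B_E(a))\cap W^S\ne0$ for some separation $E=S\sqcup T$. The next lemma is a dimension count on Bloch's incidence variety, which is studied in detail in~\cite{BDSW}.

\begin{lemma}[Radical Vectors of Small Support]\label{L:support}
$\codim\Sigma'\ge\kappa(W)$.
\end{lemma}
\begin{proof}
After shrinking $S$, we may assume that the radical vector $w$ has support exactly $S$. The conditions on $a$ are $\sum a_ew_eu_e=0$ for all $u\in W$. The map $u\mapsto(w_eu_e)_e$ has kernel $W^T$, so these are $m-\dim W^T$ independent linear conditions. Up to scale, $w$ depends on $\dim W^S-1$ parameters.
\end{proof}

The function $f_u$ in the next proof comes from rigidity theory; compare the work of Connelly, Gortler, and Theran~\cite{CGT} on conics at infinity.

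\begin{lemma}[Cut Spaces]\label{L:cut}
If $G$ is connected and $W=Z_G^\perp$, then $\Sigma\subseteq\Sigma'$.
\end{lemma}
\begin{proof}
The radical at $a$ consists of the gradients of the harmonic functions, meaning those with $\sum_{e=vv'}a_e(x_{v'}-x_v)=0$ at every vertex $v$. If $a\in\Sigma$, some nonzero element $Q$ of the symmetric square of the radical is killed by every $X_e^2$. Write $Q=\sum_{j=1}^s(dx^j)^2$ with each $x^j$ harmonic. The map $x=(x^j)\colon V\to\C^s$ then satisfies $\langle dx_e,dx_e\rangle=0$ on every edge, for the standard bilinear form.

For a vertex $u$, put $f_u(v)=\langle x_v-x_u,x_v-x_u\rangle$. Along an edge $vv'$,
\[
f_u(v')-f_u(v)=2\langle x_{v'}-x_v,x_v-x_u\rangle,
\]
so $f_u$ is harmonic. It vanishes at $u$ and at the neighbors of $u$. If every $f_u$ were zero, polarization would give $Q=0$. So some $df_u$ is a nonzero radical vector that vanishes on the set $T$ of edges at $u$. Finally $W^T\ne0$, since it contains the gradient of the indicator function of $u$.
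\end{proof}

For cycle spaces we need two facts about clique minors. A \emph{$K_s$-model} consists of $s$ disjoint, connected, pairwise adjacent sets of vertices, called branch sets. A \emph{vertex separation} $(V_1,V_2)$ is a cover of the vertex set with no edge between $V_1-V_2$ and $V_2-V_1$. Its \emph{order} is $|V_1\cap V_2|$. It \emph{cuts off} a set $\partial$ from a model if $\partial\subseteq V_1$ and some branch set lies in $V_2-V_1$.
\begin{enumerate}
\item[(a)] There is a constant $C$ such that every graph of minimum degree at least three and girth at least $C\log s$ has a $K_s$-model~\cite{DR}.
\item[(b)] Let $\partial$ be a set of $z$ vertices in a graph with a $K_s$-model, $s\ge2z$. If no vertex separation of order less than $z$ cuts off $\partial$ from the model, then there is a $K_z$-model with one vertex of $\partial$ in each branch set~\cite[Section~5]{RS13}; see also~\cite{Grid}.
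\end{enumerate}

\begin{lemma}[Cycle Spaces]\label{L:cycle}
For a suitable constant $\kappa_0$, we have $\codim\Sigma\ge\kappa$ in case (2) of Theorem~\ref{T:bott}.
\end{lemma}
\begin{proof}
We first check that the girth $g$ is at least $\kappa$. Let $S$ be a shortest cycle and $T=E-S$, so that $\dim W^T\ge m-g$. If $W^T\ne0$, this separation gives $\kappa\le g$. Otherwise $\kappa<m\le g$. By (a), we can therefore choose $\kappa_0$ so that $G$ has a $K_{6\kappa}$-model.

Suppose that $\Sigma$ has an irreducible component $Y$ of codimension $c<\kappa$. Then $c\ge1$, and $Y$ dominates $\C^{E-J}$ for some set $J$ of $c$ edges. Let $V_0$ be the set of their ends. Choose a vertex separation $(V_1,V_2)$ of least order $z$ that cuts off $V_0$ from the model. The pair $(V_0,V)$ is a candidate, so $z\le2\kappa-2$. Put $\partial=V_1\cap V_2$, let $T$ be the set of edges with an end in $V_2-V_1$, and let $H$ be the graph $(V_2,T)$. Then $T\cap J=\emptyset$. Since $G$ is connected, every component of $H$ meets $\partial$.

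Every branch set either meets $\partial$ or lies in $V_2-V_1$. At least $4\kappa$ are of the second kind, and they form a clique model in $H$. In particular, $T$ contains a cycle. If a vertex separation $(V_1',V_2')$ of $H$ of order less than $z$ cut off $\partial$ from this model, then $(V_1\cup V_1',V_2')$ would contradict the choice of $z$. By (b), $H$ has a $K_z$-model with one vertex of $\partial$ in each branch set.

Give the edges of $H$ general conductances $y_e=1/a_e$. Each function $\xi$ on $\partial$ then has a unique extension $x$ to $V_2$ that is harmonic, for the weights $y_e$, away from $\partial$. The energy
\[
\Lambda_y(\xi)=\sum_{e\in T}y_e\,(dx_e)^2
\]
is a quadratic form on the space $F$ of functions on $\partial$ modulo constants. We claim that $y\mapsto\Lambda_y$ is dominant onto $\Sym^2F^\vee$. Add $z-1$ ports to $H$, joining one vertex of $\partial$ to the others. The response of this network is the graph of $-\Lambda_y$. The network has the complete graph on $\partial$, with the same ports, as a minor. The energies of that minor are dense in $\Sym^2F^\vee$, so the claim follows from Lemma~\ref{L:minor}.

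Because $x$ is a critical point of the energy, $\partial\Lambda_y/\partial y_e$ is the form $\xi\mapsto(dx_e)^2$. By generic smoothness, these forms span $\Sym^2F^\vee$ for general $y$.

Now let $a$ be a general point of $Y$, so that its coordinates in $T$ are general. Let $N$ be the radical at $a$. For $w\in N$ we have $a_ew_e=dx_e$ for a function $x$ on $V$, unique up to a constant. Since $w$ is a cycle, $x$ is harmonic on $V_2-V_1$ for the weights $y_e$. Thus, for $e\in T$, the functional $X_e(w)=y_e\,dx_e$ factors through the map $N\to F$, $w\mapsto x|_\partial$. If this map were injective, the $X_e^2$ would span $\Sym^2N^\vee$, contrary to $a\in\Sigma$. So some nonzero $w\in N$ vanishes on $T$. As $W^T\ne0$, we have $a\in\Sigma'$. Lemma~\ref{L:support} now gives $c\ge\kappa$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:bott}]
In both cases $\codim\Sigma\ge\kappa$, by Lemmas~\ref{L:support}, \ref{L:cut}, and~\ref{L:cycle}. Apply Proposition~\ref{P:lef}, and recall that $\kappa<m$.
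\end{proof}

\begin{corollary}[The Stable Range]
Under the hypotheses of Theorem~\ref{T:bott}, the groups $\pi_j(U_W)$ with $1\le j\le\kappa-2$ are
\[
\Z,\ \Z/2,\ \Z/2,\ 0,\ \Z,\ 0,\ 0,\ 0\qquad\text{for }j\equiv1,\dots,8\pmod 8.
\]
In degrees at most $\kappa-2$, the ring $H^*(U_W,\C)$ is the exterior algebra on the classes of $\operatorname{tr}\bigl((B^{-1}dB)^{4j+1}\bigr)$, $j\ge0$, where $B$ is a matrix for $B_E|_W$. In all but finitely many characteristics,
\[
\frac{|U_W(\mathbb F_q)|}{q^{|E|}}=\prod_{j\ge1}(1-q^{1-2j})+O_G\bigl(q^{-(\kappa-1)/2}\bigr).
\]
\end{corollary}
\begin{proof}
The first two statements hold for $\cS^\times$ in this range~\cite{Bott,Br21}. For the third, apply the trace formula to $U_W$ and $\cS^\times$ as in Corollary~\ref{C:count}. The terms with $d\le\kappa-2$ agree, and the proportion of nondegenerate forms in $\cS(\mathbb F_q)$ is $\prod_{j=1}^{\lceil m/2\rceil}(1-q^{1-2j})$ by~\cite{Mac}.
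\end{proof}

\begin{example}[The Size of the Range]\label{E:range}
Let $W$ be the cut space of $K_{m+1}$ minus an edge, with $m\ge3$. Then $\kappa=m-1$, and the image of $B_E$ is the space of symmetric matrices with $b_{12}=0$. For $(x,u)$ in the unit sphere $S^{2\kappa-1}\subset\C\times\C^{m-2}$, put $v=\sqrt{-1}\,\bar u$ and
\[
b=\begin{pmatrix}x+u^{t}u&0&u^{t}\\0&\bar x+v^{t}v&v^{t}\\u&v&I\end{pmatrix}.
\]
The Schur complement of $I$ has determinant $|x|^2+|u|^4\ne0$ and depends only on the point $x$ of the unit disc. So this sphere is contractible in $\cS^\times$. It is not contractible among the nondegenerate matrices with $b_{12}=0$, because the first row maps it to $\C^{m-1}-0$ with degree one. Thus $U_W\to\cS^\times$ is not $2\kappa$-connected.
\end{example}

\begin{example}[Other Configurations]
Unlike Patterson's theorem, Theorem~\ref{T:bott} is not a statement of linear algebra alone. Let $W$ be the space of polynomials of degree less than $m$, evaluated at $2m-1$ distinct points. It has no separation at all. But $U_W$ is the space of nonsingular Hankel matrices, which is the space of based rational self-maps of $\PP^1$ of degree $m$. By Segal's theorem~\cite{Segal}, $H^5(U_W,\Q)=0$ for $m>5$, whereas $H^5(\cS^\times,\Q)\ne0$.
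\end{example}

\section{Conclusion}\label{S:con}
In each codimension, the singularities of graph hypersurfaces come from finitely many graphs. In each degree, the cohomology of their complements is built from finitely many simple pieces. For highly connected graphs, only the classes of the generic symmetric determinant survive in low degree.

Three questions remain open. The first is to bound $n(c)$ and $N(d)$ explicitly, which seems to need a proof of Proposition~\ref{P:resp} that avoids the graph minor theorem. The second is to find the least $d$ for which some $H^d(U_G)$ is not mixed Tate. The third is the exact stable range. Example~\ref{E:range} suggests that $\kappa-1$ can be replaced by $2\kappa-1$ in Theorem~\ref{T:bott}, but we have not proved this.

\end{document}
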